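# Simultaneous uniformisation of quasi-Fuchsian manifolds by CMC surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bers' theorem recovers a quasi-Fuchsian manifold from its two conformal structures at infinity. These are limits of surfaces of constant mean curvature (CMC) $H\to\pm1$. We prove that uniqueness persists at finite distance. For any $-1\le H_1<H_2\le 1$, a quasi-Fuchsian manifold is determined by the conformal structures of two minimising CMC surfaces with these mean curvatures. In particular, any two leaves of a monotone CMC foliation determine the manifold. Neither convexity nor proximity to the Fuchsian locus is assumed. When $-H_1$ and $H_2$ exceed a universal constant, every pair of conformal structures occurs, which gives a two-parameter family of global coordinates on quasi-Fuchsian space. The proof exchanges pieces of two hyperbolic manifolds and applies Perelman's volume comparison theorem.

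## 1. Introduction

Throughout, $S$ is a closed oriented surface of genus at least two, $\mathcal T(S)$ is its Teichmüller space, and $\mathcal{QF}(S)$ is the space of quasi-Fuchsian metrics on $S\times\mathbb R$ up to isotopy. A *fibre* is an embedded surface isotopic to $S\times\{0\}$. Its induced metric defines a point $c(\Sigma)\in\mathcal T(S)$.

Mean curvature means half the trace of $\nabla\nu$, where the unit normal $\nu$ points towards the upper end. The surface at height $t$ in a Fuchsian manifold therefore has mean curvature $\tanh t$. We regard $\partial^\pm_\infty M$ as fibres of mean curvature $\pm1$.

### 1.1. Conformal structures of CMC surfaces

Choudhury's thesis [Ch] studies two problems: recovering a quasi-Fuchsian manifold from data on two surfaces, and foliating it by CMC surfaces. Both are solved there near the Fuchsian locus, the first for arational measured foliations at infinity and the second jointly with Mazzoli and Seppi [CMS]. The ends are always CMC foliated [MP, Qu], and Thurston conjectured that almost-Fuchsian manifolds are CMC foliated globally.

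A monotone CMC foliation traces a path $H\mapsto c(\Sigma_H)$ in $\mathcal T(S)$, which is the projection of a Hamiltonian orbit [Ch, Chapter 5]. By Bers' theorem [Be], the two endpoints of this path determine the manifold. We show that any two of its points, with their values of $H$, do so. The result does not require a foliation to exist.

Call $U\subset M$ a *lower domain* if it is a closed region with smooth compact boundary which contains a neighbourhood of the lower end and misses a neighbourhood of the upper end.

**Definition 1.1.** Let $\Sigma=\partial U$ bound a lower domain, and let $U'$ range over the sets of finite perimeter with $U\triangle U'$ bounded. For $|H|<1$, the surface $\Sigma$ is *$H$-minimising* if, for all $U'$,
$$\operatorname{Area}(\Sigma)\le \operatorname{Per}(U')+2H\operatorname{Vol}(U\setminus U')-2H\operatorname{Vol}(U'\setminus U).$$
It is *admissible* if, for all $U'$,
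$$\operatorname{Area}(\Sigma)\le \operatorname{Per}(U')+2\operatorname{Vol}(U\triangle U').$$
By convention, $\partial_\infty^\pm M$ are admissible and $(\pm1)$-minimising.

Every quasi-Fuchsian manifold has an $H$-minimising surface for every $H$, and such surfaces are admissible. So are the leaves of any CMC foliation of $M$ by fibres with $|H|\le1$, and all fibres with principal curvatures in $(-1,1)$. See §2.2.

**Theorem 1.2.** *Let $-1\le H_1<H_2\le1$ and $M,M'\in\mathcal{QF}(S)$. Let $\Sigma_1,\Sigma_2$ be admissible fibres of $M$ of constant mean curvatures $H_1,H_2$, with $\Sigma_1$ strictly below $\Sigma_2$. Let $\Sigma_1',\Sigma_2'$ be fibres of $M'$ with the same properties. If*
$$c(\Sigma_1)=c(\Sigma_1')\quad\text{and}\quad c(\Sigma_2)=c(\Sigma_2'),$$
*then $M=M'$ in $\mathcal{QF}(S)$, by an isometry taking $\Sigma_i$ to $\Sigma_i'$.*

The case $(H_1,H_2)=(-1,1)$ is the uniqueness part of Bers' theorem. The case $(0,1)$ shows that an almost-Fuchsian manifold is determined, among almost-Fuchsian manifolds, by the conformal structures of its minimal surface and of one end. The two surfaces may also lie in the same end.

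An $H$-minimising surface is not required to be a fibre. The following version allows any topology, so it applies to every quasi-Fuchsian manifold and all mean curvatures.

**Theorem 1.3.** *Let $-1\le H_1<H_2\le 1$. Let $\Sigma_i$ and $\Sigma_i'$ be $H_i$-minimising surfaces of $M,M'\in\mathcal{QF}(S)$. Suppose that a diffeomorphism between the closed regions which they bound takes $\Sigma_i$ conformally to $\Sigma_i'$ for $i=1,2$. Then $M$ and $M'$ are isometric.*

For large mean curvature we also obtain existence.

**Theorem 1.4.** *There is a constant $H_0\in(0,1)$, independent of $S$, with the following properties. For $|H|\ge H_0$, every $M\in\mathcal{QF}(S)$ has exactly one $H$-minimising surface $\Sigma_H$, and it is a fibre. For $H_1\in[-1,-H_0]$ and $H_2\in[H_0,1]$, the map*
$$\mathcal{QF}(S)\to\mathcal T(S)\times\mathcal T(S),\qquad M\mapsto\big(c(\Sigma_{H_1}),c(\Sigma_{H_2})\big)$$
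*is a homeomorphism.*

Theorem 1.2 has the following consequence for the Hamiltonian orbits mentioned above.

**Corollary 1.5.** *If $M$ has a monotone CMC foliation and is not Fuchsian, then $H\mapsto c(\Sigma_H)$ is injective on $[-1,1]$. The paths of two distinct monotonically foliated manifolds agree for at most one value of $H$.*

The argument also works for a non-elementary convex cocompact manifold of infinite volume, even with compressible boundary. For $0<H<1$, call a non-empty compact minimiser of $\operatorname{Per}-2H\operatorname{Vol}$ an *$H$-isoperimetric region*.

**Theorem 1.6.** *If a diffeomorphism between $H$-isoperimetric regions of two such manifolds is conformal on the boundary, then its restriction to the boundary extends to an isometry of the regions.*

We do not settle Thurston's foliation conjecture. We also do not know whether admissibility can be dropped from Theorem 1.2.

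### 1.2. Comparison with other boundary data

A hyperbolic manifold with smooth strictly convex boundary is determined by the first, or by the third, fundamental form of the boundary [Sc1]. Dular and Schlenker proved the corresponding statements for convex cores [DS1, DS2]. For measured foliations at infinity there are results near the Fuchsian locus [Ch, CM]. See [Sc2] for a survey.

Our data are the conformal class and the mean curvature. Anderson showed that these give an elliptic boundary value problem for Einstein metrics [An], and physicists study them as conformal boundary conditions [Wi, AM]. We know of no earlier global uniqueness theorem for these data in the quasi-Fuchsian setting. They differ from Uhlenbeck's data [Uh], which prescribe a conformal class and a quadratic differential on a single surface.

| At infinity | On two CMC surfaces |
|---|---|
| Conformal boundary | Induced conformal structures |
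| Schwarzians at infinity | Traceless second fundamental forms |
| Renormalised volume | $W=\operatorname{Vol}-\frac12\int h\,dA$, with $h$ the outward mean curvature [KS] |
| Bers' theorem | Theorems 1.2 and 1.4 |

### 1.3. Method and outline

Let $K\subset M$ and $K'\subset M'$ be the regions between the two surfaces. We remove $K$ from $M$ and glue in $K'$ by the conformal boundary map. This defines a new conformal structure on $M$.

- In §3, Perelman's theorem gives an upper bound for a Yamabe functional of this conformal structure.
- In §4, we bound the functional from below, assuming two trace inequalities. This gives $W(K)\le W(K')$, and symmetry gives equality. Equality forces both fundamental forms of the boundaries to agree.
- In §5, we prove the trace inequalities for admissible CMC surfaces and deduce the uniqueness statements.
- In §6, we prove Theorem 1.4, using a uniform version of the construction in [Qu, CMS].

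Applying Perelman's theorem to cut-and-paste metrics is an idea of Agol, Storm and Thurston [AST], who cut along minimal surfaces. Corners are treated as in [Mi, LL], and the boundary terms of the functional go back to Escobar [Es]. Related volume comparisons in infinite volume appear in [BC, DKM, VV, SV].

## 2. Preliminaries

### 2.1. Epstein coordinates

Let $M$ be convex cocompact, and let $\sigma$ be a conformal metric on a component of $\partial_\infty M$. Epstein's construction [Ep, KS] gives a map $(x,t)\mapsto M$ whose $t$-lines are geodesics ending at $x$. It pulls back the hyperbolic metric to
$$dt^2+e^{2t}\sigma\big((1+e^{-2t}A)\,\cdot\,,(1+e^{-2t}A)\,\cdot\,\big).\tag{1}$$
Here $A$ is self-adjoint, and $\operatorname{tr}A$ is $-\frac12$ times the curvature of $\sigma$. For large $t$, the coordinates $(x,e^{-t})$ form a collar of the boundary at infinity. The level $t$ has mean curvature
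$$H_t=\frac{1-e^{-4t}\det A}{1+e^{-2t}\operatorname{tr}A+e^{-4t}\det A}.\tag{2}$$

Let $\hat g$ be the hyperbolic metric at infinity, and let $A_v$ be the operator associated with $\sigma=e^{2v}\hat g$. Then
$$e^{2v}\hat g(A_v\cdot,\cdot)=\hat g(A_0\cdot,\cdot)+\tfrac12\big(\operatorname{Hess}v-dv\otimes dv+\tfrac12|dv|^2\hat g\big).\tag{3}$$
We have $\operatorname{tr}A_0=\frac12$. The traceless part of $A_0$ is, up to sign, half the real part of the Schwarzian at infinity. If $M$ is quasi-Fuchsian, the Kraus–Nehari bound places the eigenvalues of $A_0$ in $[-\frac12,1]$. Cauchy's estimates then bound $\nabla A_0$ by a universal constant.

### 2.2. Minimising and admissible surfaces

**Lemma 2.1.** *Let $\Sigma=\partial U$ bound a lower domain. Let $X$ be a locally Lipschitz vector field on $M$ with $|X|\le1$ and $X=\nu$ on $\Sigma$.*

1. *If $|\operatorname{div}X|\le2$, then $\Sigma$ is admissible.*
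2. *If $\operatorname{div}X<2H$ almost everywhere in $U$, and $\operatorname{div}X>2H$ almost everywhere outside $U$, then $\Sigma$ is the unique $H$-minimising surface.*

*Proof.* The divergence theorem gives
$$\operatorname{Per}(U')-\operatorname{Area}(\Sigma)\ge\int_{U'\setminus U}\operatorname{div}X-\int_{U\setminus U'}\operatorname{div}X.$$
Both statements follow. ∎

Part 1 applies to the unit normal of a foliation with $|H|\le 1$. In particular it applies to the equidistant foliation of a fibre with principal curvatures in $(-1,1)$. Part 2 applies to the unit normal of a monotone CMC foliation.

**Lemma 2.2.** *For each $|H|<1$ there is an $H$-minimising surface, and any such surface has constant mean curvature $H$. If $\partial U_i$ is $H_i$-minimising and $H_1<H_2$, then $U_1\subset\operatorname{int}U_2$.*

*Proof.* By (2), $\operatorname{div}\partial_t>2|H|$ far out in both ends. Filling in the lower end and cutting off the upper end there does not increase $\operatorname{Per}-2H\operatorname{Vol}$, where volume is measured relative to a fixed lower domain. The direct method and regularity theory in dimension three [Mag] give a minimiser with smooth CMC boundary.

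Compare $U_1$ with $U_1\cap U_2$, and $U_2$ with $U_1\cup U_2$. Submodularity of the perimeter gives $(H_2-H_1)\operatorname{Vol}(U_1\setminus U_2)\le0$, so $U_1\subset U_2$. A point of contact between the boundaries would force $H_1\ge H_2$. ∎

### 2.3. Three results on closed hyperbolic manifolds

**Theorem 2.3** (Perelman; see [AST, §2] and [KL]). *Let $(N,g)$ be a closed hyperbolic 3-manifold. Every smooth metric on $N$ of scalar curvature at least $-6$ has volume at least $\operatorname{Vol}(N,g)$.*

By scaling, $N$ has no metric of non-negative scalar curvature. The negative case of the Yamabe problem therefore gives a unique metric of scalar curvature $-6$ in each conformal class on $N$.

**Theorem 2.4** (Brooks [Br]). *A convex cocompact Kleinian group has arbitrarily small quasiconformal deformations which are contained in cocompact discrete groups.*

**Theorem 2.5** (Agol [Ag]). *Every finitely generated subgroup of a cocompact lattice in $\operatorname{Isom}(\mathbb H^3)$ is an intersection of finite index subgroups.*

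## 3. A volume comparison for metrics with corners

For a smooth metric $\gamma$ on a compact 3-manifold $C$ and a Lipschitz function $\varphi$, put
$$F(\gamma,\varphi)=\int_C\big(8|d\varphi|^2+R_\gamma\varphi^2+2\varphi^6\big)\,dV_\gamma,\qquad \mathcal Y(\gamma)=\inf_\varphi F(\gamma,\varphi).$$
Here $R_\gamma$ is the scalar curvature. No boundary condition is imposed on $\varphi$, and the infimum may be restricted to $\varphi\ge0$.

Now let $C$ be a compact smooth domain in a convex cocompact manifold $(M,g)$. A *competitor* is a Lipschitz metric on $C$ which equals $g$ near $\partial C$. We extend $F$ to competitors as in [LL].

For smooth metrics one has $R_\gamma\,dV_\gamma=(\operatorname{div}_gV+Q)\,dV_g$. The vector field $V$ and the function $Q$ are smooth expressions in $\gamma$ and $\nabla^g\gamma$, and $V$ is linear in $\nabla^g\gamma$. For a competitor, we define the scalar curvature term of $F$ to be
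$$\int_C\big(Q\varphi^2-V(\varphi^2)\big)\,dV_g.$$

Suppose $\gamma$ is smooth up to the boundary on each side of a closed cooriented surface $\Sigma$. Integrating by parts on each side shows that this term equals
$$\int_{C\setminus\Sigma}R_\gamma\varphi^2\,dV_\gamma+4\int_\Sigma(h_{\rm in}-h_{\rm out})\,\varphi^2\,dA_\gamma.\tag{4}$$
Both mean curvatures are taken with the normal pointing from the inner side to the outer side.

**Lemma 3.1.** *We have $\mathcal Y(\gamma_n)\to\mathcal Y(\gamma)$ in each of these cases:*

1. *the metrics are smooth and $\gamma_n\to\gamma$ in $C^2$;*
2. *the metrics are competitors, $\gamma_n\to\gamma$ uniformly, and $\nabla^g\gamma_n\to\nabla^g\gamma$ boundedly almost everywhere.*

*Proof.* The coefficients of the functionals are uniformly bounded. The terms $|d\varphi|^2$ and $\varphi^6$ absorb the others, so $F(\gamma_n,\varphi)\ge a\|\varphi\|^2_{H^1}-b$ with $a>0$ and $b$ independent of $n$. All the infima can thus be taken over one bounded subset of $H^1\subset L^6$.

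The coefficients of $|d\varphi|^2$ and $\varphi^6$ converge uniformly, and the remaining coefficients converge in $L^3$. By Hölder's inequality, the functionals converge uniformly on this subset. ∎

**Proposition 3.2.** *Every competitor $\gamma$ satisfies $\mathcal Y(\gamma)\le-4\operatorname{Vol}_g(C)$.*

*Proof.* By mollifying $\gamma-g$ and using Lemma 3.1, we may assume that $\gamma$ is smooth.

Suppose first that $(C,g)$ embeds isometrically in the regular part of a closed hyperbolic orbifold. Take a finite regular orientable manifold cover $N$, and let $\hat C\subset N$ be the preimage of $C$. Lift $\gamma$ to $\hat C$ and extend it by the hyperbolic metric.

Let $u^4\gamma$ be the conformal metric of scalar curvature $-6$ on $N$. By uniqueness, $u$ is invariant under the deck group. Theorem 2.3 gives
$$\int_N\big(8|du|^2+R_\gamma u^2+2u^6\big)\,dV_\gamma=-4\operatorname{Vol}(N,u^4\gamma)\le-4\operatorname{Vol}(N,g).$$
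Outside $\hat C$ the integrand is at least $-4$, because
$$-6s^2+2s^6=-4+2(s^2-1)^2(s^2+2).\tag{5}$$
So the integral over $\hat C$ is at most $-4\operatorname{Vol}_g(\hat C)$. Dividing by the degree of the cover proves the claim in this case.

In general, write $M=\mathbb H^3/\Gamma$. Theorem 2.4 gives quasiconformal deformations $\Gamma_n\to\Gamma$ contained in cocompact lattices $\Lambda_n$. Their dilatations tend to one, so the quotients converge geometrically. Hence there are embeddings $C\to\mathbb H^3/\Gamma_n$ whose induced metrics $g_n$ converge smoothly to $g$.

Choose a compact set $P\subset\mathbb H^3$ which projects onto the image of $C$. Only finitely many $\lambda\in\Lambda_n\setminus\Gamma_n$ satisfy $\lambda P\cap P\neq\emptyset$. By Theorem 2.5, some finite index subgroup of $\Lambda_n$ contains $\Gamma_n$ and none of these elements. Then $(C,g_n)$ embeds in the regular part of the corresponding orbifold, as in Scott's criterion [Sco].

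The first case gives $\mathcal Y(\gamma+g_n-g)\le-4\operatorname{Vol}_{g_n}(C)$ for large $n$. Lemma 3.1 lets us pass to the limit. ∎

## 4. Exchanging two domains

In this section $M$ and $M'$ are non-elementary convex cocompact manifolds of infinite volume. A *domain* is a closed region $K\subset M$ whose boundary $\Sigma$ is a non-empty smooth compact surface. It may contain some ends of $M$. We write $\overline K$ for its closure in $M\cup\partial_\infty M$, and $h$ for the outward mean curvature of $\Sigma$.

**Definition 4.1.** The domain $K$ is *balanced* if there are $\theta\in(0,1)$ and a compact set $C_0\subset M$ such that all locally Lipschitz functions $G\ge0$ satisfy
$$\int_\Sigma hG\le\theta\int_{C_0\cap K}\big(|dG|+2G\big),\qquad -\int_\Sigma hG\le\theta\int_{C_0\setminus K}\big(|dG|+2G\big).\tag{6}$$

**Theorem 4.2.** *Let $K\subset(M,g)$ and $K'\subset(M',g')$ be balanced domains. Let $f:\overline K\to\overline{K'}$ be a diffeomorphism with $f(\Sigma)=\Sigma'$. Suppose that $f$ is conformal on all of $\partial\overline K$ and that $h'\circ f=h$. Then $f|_\Sigma$ preserves the first and second fundamental forms.*

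We identify $K'$ with $K$ through $f$, and use primes for the quantities of $g'$. We may take the same $\theta$ for both domains.

### 4.1. The glued metric

Write $I=w^4I'$ for the two induced metrics on $\Sigma$. By uniqueness of collars, we can isotope $f$ relative to $\partial\overline K$ so that:

- $g=w^4g'$ as tensors on $TM|_\Sigma$;
- far out in each end of $K$, the map $f$ preserves the Epstein coordinates of the hyperbolic metrics at infinity.

Extend $w$ to a smooth positive function on $K$ which equals $1$ outside a compact set.

In the ends of $K$, both $g$ and $g'$ now have the form (1), with the same $\sigma=\hat g$ and with operators $A,A'$ of trace $\frac12$. For large $T$, define a metric $g_T$ on $K$ as follows. It equals $g'$ up to the level $t=T$, and it equals $g$ beyond $t=T+1$. On the shell between these levels, it is given by (1) with the operator
$$A_t=\chi(t-T)A+(1-\chi(t-T))A',$$
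where $\chi$ is a fixed cutoff function. If $K$ is compact, simply put $g_T=g'$.

**Lemma 4.3.** *On the shell, the scalar curvature $R_T$ of $g_T$ is $-6+O(e^{-4T})$.*

*Proof.* The levels have shape operator $B=1+\partial_t(e^{-2t}A_t)+O(e^{-4t})$. Since $\operatorname{tr}A_t=\frac12$, we have, up to $O(e^{-4t})$,
$$\operatorname{tr}B=2-e^{-2t},\qquad \partial_t\operatorname{tr}B=2e^{-2t},\qquad \operatorname{tr}B^2=2-2e^{-2t}.$$
To the same order, their Gauss curvature is $\kappa=-e^{-2t}$. Substitute these into
$$R_T=2\kappa-2\partial_t\operatorname{tr}B-(\operatorname{tr}B)^2-\operatorname{tr}B^2.\qquad∎$$

Let $C=C_T$ be obtained by cutting off all ends of $M$ at $t=T+2$. Define
$$\gamma=w^4g_T\ \text{ on }C\cap K,\qquad\gamma=g\ \text{ on }C\setminus K.$$
This is a competitor. Put
$$D_T=4\operatorname{Vol}_g(C\cap K)-4\operatorname{Vol}_{g_T}(C\cap K)+2\int_\Sigma h\,(dA'-dA).$$

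The volume density of (1) is $e^{2t}+\operatorname{tr}A+e^{-2t}\det A$. The densities of $g$, $g'$ and $g_T$ therefore differ by $O(e^{-2t})$. It follows that $D_T$ has a finite limit $D$, and that *$D$ changes sign when the roles of $K$ and $K'$ are exchanged*. For compact domains, $D=4(W(K)-W(K'))$.

### 4.2. A lower bound for the functional

Given a Lipschitz function $\varphi\ge0$ on $C$, put $u=w\varphi$ on $C\cap K$ and $v=\varphi$ on $C\setminus K$. Define
$$e(u)=8|du|^2+2(u^2-1)^2(u^2+2),$$
$$E(\varphi)=\int_{C\cap K}e(u)\,dV_{g_T}+\int_{C\setminus K}e(v)\,dV_g.$$
Norms are taken with $g_T$ in the first integral and with $g$ in the second.

**Lemma 4.4.** *Let $\mu=(1-\theta)/2$. For large $T$,*
$$F(\gamma,\varphi)+4\operatorname{Vol}_g(C)\ge D+\mu E(\varphi)-o(1),\tag{7}$$
*where $o(1)$ tends to zero as $T\to\infty$ and does not depend on $\varphi$.*

*Proof.* The expression $\int(8|d\varphi|^2+R\varphi^2+2\varphi^6)+4\int_\Sigma h\varphi^2$ is conformally covariant. So (4) gives
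$$F(\gamma,\varphi)=\int_{C\cap K}\big(8|du|^2+R_Tu^2+2u^6\big)+\int_{C\setminus K}\big(8|dv|^2-6v^2+2v^6\big)+4\int_\Sigma h\,(u^2dA'-v^2dA).$$

On $\Sigma$ we have $u^4dA'=v^4dA$. We may therefore subtract $2\int_\Sigma h\,(u^4dA'-v^4dA)$, which is zero. Using (5) and $4s^2-2s^4=2-2(s^2-1)^2$, we obtain
$$F(\gamma,\varphi)+4\operatorname{Vol}_g(C)=D_T+E(\varphi)-2\int_\Sigma h(u^2-1)^2dA'+2\int_\Sigma h(v^2-1)^2dA+\int_{C\cap K}(R_T+6)u^2.$$

For $G=(u^2-1)^2$ there is the pointwise bound
$$2\big(|dG|+2G\big)=8u\,|u^2-1|\,|du|+4G\le8|du|^2+2u^2G+4G=e(u).$$
The same bound holds for $v$. Apply the first inequality of (6) for $K'$ and the second for $K$. For large $T$, the two boundary integrals then contribute at least $-\theta E(\varphi)$.

Finally, $R_T+6$ vanishes off the shell, the shell has volume $O(e^{2T})$, and $u^2\le2+e(u)$. By Lemma 4.3, the last integral is at most $O(e^{-2T})+O(e^{-4T})E(\varphi)$ in absolute value. This proves (7). ∎

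### 4.3. Proof of Theorem 4.2

*The first fundamental forms agree.* Proposition 3.2 and (7) give
$$D+\mu\inf_\varphi E(\varphi)\le o(1).$$
Hence $D\le0$. Exchanging $K$ and $K'$ gives $-D\le0$. So $D=0$, and there are functions $\varphi_T\ge0$ with $E(\varphi_T)\to0$.

We have $e(u)\ge8|du|^2+4(u-1)^2$ for $u\ge0$. The corresponding functions $u_T$ and $v_T$ therefore tend to $1$ in $H^1$ on the two halves of a fixed collar of $\Sigma$. Their traces on $\Sigma$ satisfy $u_T=wv_T$. Thus $w=1$ on $\Sigma$, which means $I=I'$. From now on we take $w\equiv1$.

*The second fundamental forms agree.* Let $k$ be a smooth symmetric tensor supported in a fixed collar $\mathcal N$ of $\Sigma$. For small $s$, the metric $\gamma_s=\gamma+sk$ is a competitor. Below, $c$ denotes constants independent of $s$, $T$ and $\varphi$.

By (4), $F(\gamma_s,1)$ is the sum of the Einstein–Hilbert actions $\int(R+2)$ of the two sides, each with its Gibbons–Hawking–York term on $\Sigma$. Both sides are hyperbolic at $s=0$, so the interior terms of the first variation vanish. Since $I=I'$ and $h=h'$, the boundary terms give
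$$F(\gamma_s,1)-F(\gamma,1)=sL(k)+O(s^2),\qquad L(k)=\int_\Sigma\langle I\!I-I\!I',k\rangle\,dA.$$

The coefficients of $F(\gamma_s,\cdot)-F(\gamma,\cdot)$ are supported in $\mathcal N$ and are $O(s)$ in $L^\infty$. The value of this difference at $\varphi$ thus differs from its value at $1$ by at most
$$c|s|\int_{\mathcal N}\big(|d\varphi|^2+\varphi|d\varphi|+|\varphi^2-1|+|\varphi^6-1|\big)\le c|s|\big(\sqrt{E(\varphi)}+E(\varphi)\big).$$
Here we used the Cauchy–Schwarz inequality, the bound $\varphi\le1+|\varphi^2-1|$, and the identity
$$\varphi^6-1=3(\varphi^2-1)+(\varphi^2-1)^2(\varphi^2+2).$$

Combine this with (7) and write $E=E(\varphi)$. For small $s$,
$$F(\gamma_s,\varphi)+4\operatorname{Vol}_g(C)\ge sL(k)-cs^2+\tfrac\mu2E-c|s|\sqrt E-o(1)\ge sL(k)-cs^2-o(1).$$
By Proposition 3.2, the infimum of the left side over $\varphi$ is at most zero. Letting $T\to\infty$ gives $sL(k)\le cs^2$ for all small $s$ of either sign. Hence $L(k)=0$ for every $k$, and $I\!I=I\!I'$. ∎

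## 5. Uniqueness for CMC surfaces

Let $\Sigma_1,\Sigma_2$ be admissible surfaces of constant mean curvatures $H_1<H_2$ in a quasi-Fuchsian manifold, with $\Sigma_1$ strictly below $\Sigma_2$. They need not be fibres, and one of them may be at infinity. Let $K$ be the region between them. Its outward mean curvature is $H_2$ on $\Sigma_2$ and $-H_1$ on $\Sigma_1$. Put $t_i=\operatorname{artanh}H_i$.

### 5.1. The region between two CMC surfaces is balanced

**Lemma 5.1.** *If both surfaces lie in $M$, their distance $d$ is at least $t_2-t_1$.*

*Proof.* A shortest segment from $\Sigma_1$ to $\Sigma_2$ lies in $K$ and has tangent vector $\nu$ at both endpoints. Multiply two parallel orthonormal normal fields along it by a function $a$. The sum of the two second variations of length is non-negative, so
$$0\le\int_0^d(a'^2+a^2)\,ds+H_1a(0)^2-H_2a(d)^2.$$
For $a(s)=\cosh(s+t_1)$, the right side equals $a(d)^2\big(\tanh(d+t_1)-H_2\big)$. ∎

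**Lemma 5.2.** *Let $\Sigma$ be admissible. Let $\Omega$ be a closed region on one side of $\Sigma$, whose smooth boundary contains $\Sigma$. Every compactly supported Lipschitz function $G\ge0$ on $\Omega$ satisfies*
$$\int_\Sigma G-\int_{\partial\Omega\setminus\Sigma}G\le\int_\Omega\big(|dG|+2G\big).$$

*Proof.* Put $\Omega_s=\{G>s\}$. In Definition 1.1, take $U'=U\setminus\Omega_s$ or $U'=U\cup\Omega_s$, according to the side on which $\Omega$ lies. For almost every $s>0$, this gives
$$\operatorname{Area}(\Sigma\cap\Omega_s)\le\operatorname{Area}\big((\partial\Omega\setminus\Sigma)\cap\Omega_s\big)+\operatorname{Per}(\Omega_s;\operatorname{int}\Omega)+2\operatorname{Vol}(\Omega_s).$$
Integrate in $s$ and use the coarea formula. ∎

**Proposition 5.3.** *The domain $K$ is balanced.*

*Proof.* Write $x^\pm=\max(\pm x,0)$, and let $d_i$ be the distance to $\Sigma_i$. Terms belonging to a surface at infinity are omitted throughout. Let $m<1$ be the largest $|H_i|$ among the remaining surfaces.

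Each weight $y=\tanh\big((\pm t_i-d_i)^+\big)$ has compact support and satisfies
$$0\le y\le m,\qquad|dy|+2y\le1-y^2+2y\le2-(1-m)^2.$$
With $\theta=1-\frac12(1-m)^2\ge m$, we get
$$|d(yG)|+2yG\le\theta\big(|dG|+2G\big).\tag{8}$$
The left side vanishes almost everywhere on $\{y=0\}$.

We start with the second inequality of (6). Below $\Sigma_1$, apply Lemma 5.2 to $yG$ with $y=\tanh((t_1-d_1)^+)$. By (8), this bounds $H_1^+\int_{\Sigma_1}G$. Above $\Sigma_2$, the weight $y=\tanh((-t_2-d_2)^+)$ bounds $H_2^-\int_{\Sigma_2}G$ in the same way. The two regions are disjoint, so the second inequality follows.

For the first inequality, use the following weights on $K$:
$$y_1=\tanh\big((-t_1-d_1)^+\big),\qquad y_2=\tanh\big((t_2-d_2)^+\big).$$
Lemma 5.1 gives $d_1+d_2\ge t_2-t_1$. Hence $\{y_1>0\}$ and $\{y_2>0\}$ are disjoint, and
$$y_1=H_1^-,\ \ y_2\le H_1^+\ \text{ on }\Sigma_1,\qquad y_2=H_2^+,\ \ y_1\le H_2^-\ \text{ on }\Sigma_2.$$
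Apply Lemma 5.2 on $\Omega=K$ to the surface $\Sigma_i$ and the function $y_iG$, and add the two results. By (8),
$$H_2\int_{\Sigma_2}G-H_1\int_{\Sigma_1}G\le\theta\int_{K\cap\{y_1+y_2>0\}}\big(|dG|+2G\big).$$
This is the first inequality of (6). ∎

### 5.2. Conclusion of the proofs

*Proof of Theorem 1.2.* If both surfaces are at infinity, this is Bers' theorem. Otherwise $K$ and $K'$ are balanced by Proposition 5.3.

The closed region between two disjoint fibres is a product. The two conformal maps $\Sigma_i\to\Sigma_i'$ respect the markings, so they extend to a marking-preserving diffeomorphism $\overline K\to\overline{K'}$. By Theorem 4.2, each finite $\Sigma_i$ has the same fundamental forms as $\Sigma_i'$.

By the fundamental theorem of surface theory, their lifts to $\mathbb H^3$ differ by an orientation-preserving isometry. This isometry conjugates the two holonomy representations of $\pi_1S$, so $M=M'$. The conjugating isometry is unique, so it is the same for both surfaces. ∎

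*Proof of Theorem 1.3.* Again we may assume that some $\Sigma_i$ lies in $M$. Lemma 2.2, Proposition 5.3 and Theorem 4.2 show that $\Sigma_i$ and $\Sigma_i'$ have the same fundamental forms.

Some component of $\Sigma_i$ separates the two ends of $M$. It projects to $S$ with degree $\pm1$, so its fundamental group surjects onto $\pi_1M$. As above, the holonomy group of $M$ is then conjugate to a subgroup of that of $M'$. A subgroup of $\pi_1S$ isomorphic to $\pi_1S$ is the whole group. Hence $M$ and $M'$ are isometric. ∎

*Proof of Corollary 1.5.* The second statement is Theorem 1.2. For the first, suppose $c(\Sigma_{H_1})=c(\Sigma_{H_2})$ with $H_1<H_2$. In the Fuchsian manifold with this conformal structure, all CMC leaves have that same conformal structure. By Theorem 1.2, $M$ is this Fuchsian manifold. ∎

*Proof of Theorem 1.6.* Let $K$ be an $H$-isoperimetric region. The proof of Lemma 5.2, with $U=\Omega=K$, gives the first inequality of (6) with $\theta=H$. The second is trivial because $H>0$. So Theorem 4.2 applies.

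Replacing $K$ by $K'$ therefore produces a complete hyperbolic manifold $M''$, with a homeomorphism $M\to M''$ which is isometric outside $K$. By Marden's isomorphism theorem [Mar], a homeomorphism of convex cocompact manifolds which is conformal at infinity is homotopic to an isometry with the same boundary values. This isometry agrees with our homeomorphism near infinity.

Every component of $M\setminus K$ is unbounded, since filling a bounded one would decrease $\operatorname{Per}-2H\operatorname{Vol}$. The two maps thus agree on all of $M\setminus K$. The isometry restricts to the required map $K\to K'$. ∎

## 6. Existence for large mean curvature

We treat the upper end, with $H$ close to $1$. The lower end is symmetric. All constants in this section are independent of $M$ and $S$.

### 6.1. A uniform construction of the CMC surface

Put
$$e^{-2T}=\frac{2(1-H)}H,\qquad\delta=\frac{2(1-H^2)}{H^2}.$$
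By (2), the level $T$ of the Epstein map of $e^{2v}\hat g$ has constant mean curvature $H$ exactly when
$$\operatorname{tr}A_v+\delta\det A_v=\tfrac12.\tag{9}$$
By (3), $\operatorname{tr}A_v=\frac12e^{-2v}(1+\Delta v)$. So $v=0$ solves (9) for $\delta=0$, and the linearisation there is $\frac12(\Delta-2)$.

Measure Hölder norms on unit balls of the universal cover $\mathbb H^2$. The maximum principle and the interior Schauder estimates give a universal bound for $(\Delta-2)^{-1}:C^{0,\alpha}\to C^{2,\alpha}$. By §2.1, $A_0$ is universally bounded in $C^{0,\alpha}$.

The contraction mapping theorem now applies for all $\delta$ below a universal constant. It gives a solution of (9) with $\|v\|_{C^{2,\alpha}}=O(\delta)$, unique in a fixed small ball. This solution depends continuously on $M$ and is smooth by elliptic regularity. For small $\delta$, the operator $A=A_v$ has eigenvalues in $[-2,2]$ and trace at least $\frac13$.

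By (1) and (2), there is a universal $\tau_0$ such that the levels $t\ge\tau_0$ are immersed, are strictly locally convex, and satisfy
$$0<H_t\le1-\tfrac14e^{-2t},\qquad\partial_tH_t>0.\tag{10}$$

**Lemma 6.1.** *The Epstein map embeds $S\times(\tau_0,\infty)$ in $M$.*

*Proof.* On $S\times[\tau_0,\infty)$ the map is a proper immersion, and it is an embedding for large $t$. Suppose it embeds $S\times(\tau,\infty)$ for some $\tau>\tau_0$.

The complement of the image lifts to a closed set $Z\subset\mathbb H^3$. This set is convex, because it is the intersection of the connected locally convex regions bounded by the higher levels. It contains the lift of the level $\tau$.

At a point of that level, the ray $t>\tau$ minimises the distance to $Z$. The ray is therefore normal to a supporting half-space. There is only one such half-space, because $Z$ contains a smooth strictly convex sheet through the point. So the point determines the ray, and the map is injective on $S\times[\tau,\infty)$.

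By properness and local injectivity, it remains injective slightly below $\tau$. The lemma follows by taking the infimum of such $\tau$. ∎

### 6.2. The surface is minimising

Let $\tau_1=\tau_0+1+4e^{2(\tau_0+1)}$. Define a continuous non-decreasing function $y$ by
$$y(t)=\begin{cases}\frac12(t-\tau_0)&\tau_0\le t\le\tau_0+1,\\[2pt] 1-\frac18(\tau_1-t)e^{-2t}&\tau_0+1\le t\le\tau_1,\\[2pt] 1&t\ge\tau_1.\end{cases}$$
Put $X=y(t)\partial_t$ on the end given by Lemma 6.1, and $X=0$ on the rest of $M$. On this end, $\operatorname{div}X=y'+2yH_t$.

On the first interval, $\operatorname{div}X\le\frac32$. On the second, $y\ge\frac12$ and $y'=\frac18e^{-2t}+2(1-y)$. There (10) gives
$$\operatorname{div}X\le2+e^{-2t}\big(\tfrac18-\tfrac y2\big)\le2-\tfrac18e^{-2\tau_1}.$$

Choose $H_0<1$ so that, for $H_0\le H<1$, the construction of §6.1 applies, $T>\tau_1$, and $2H>2-\frac18e^{-2\tau_1}$. For $t\ge\tau_1$, the divergence $2H_t$ increases strictly with $t$ and equals $2H$ at $t=T$.

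Hence $\operatorname{div}X<2H$ below the level $T$, and $\operatorname{div}X>2H$ above it. By Lemma 2.1, this level is the unique $H$-minimising surface $\Sigma_H$. It is a fibre.

### 6.3. Proof of Theorem 1.4

The first assertion has just been proved. Let $\Phi(M)=\big(c(\Sigma_{H_1}),c(\Sigma_{H_2})\big)$. This map is continuous by §6.1. It is injective by Lemma 2.2 and Theorem 1.2. Both spaces are manifolds of the same dimension, so $\Phi$ is open by invariance of domain.

By (1), the conformal structure of $\Sigma_H$ lies within a universally bounded Teichmüller distance of the conformal structure at the corresponding end. Thus $\Phi$ is at bounded distance from Bers' homeomorphism, and so it is proper. Its image is open and closed in the connected space $\mathcal T(S)\times\mathcal T(S)$. Hence $\Phi$ is a homeomorphism. ∎

## 7. Future research

Admissibility enters the uniqueness proof only through the inequalities (6), and these weaken as $H\to0$.

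**Question 7.1.** Is the region between two disjoint CMC fibres with $|H_i|<1$ always balanced?

A positive answer would remove admissibility from Theorem 1.2.

**Question 7.2.** For $H_1<H_2$ outside the range of Theorem 1.4, which pairs of conformal structures are realised by admissible fibres?

If Thurston's conjecture holds with monotone foliations, Theorem 1.2 gives an injection of the whole almost-Fuchsian space into $\mathcal T(S)\times\mathcal T(S)$ for every such pair.
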